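\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Leg}{\mathfrak{Leg}}
\newcommand{\FLeg}{\mathfrak{FLeg}}
\newcommand{\Emb}{\mathfrak{Emb}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\U}{\operatorname{U}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A slice--Bennequin inequality for families]{A slice--Bennequin inequality for families of Legendrian and transverse embeddings}
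\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the slice--Bennequin inequality to families. A smoothly trivial family of long Legendrian embeddings in the standard $\NS^3$ is formally classified by a map to $\Omega^2\NS^2$, and so it has Stiefel--Whitney classes $w_k$. We prove that $w_k\neq0$ forces $\tb+|\Rot|+2k\leq 2g_4-1$, together with the transverse analogue. The bound holds for every knot type and is attained for every $k$. As an application, the $h$--principle fails on every connected component of the space of Legendrian embeddings, and we compute the exact number of stabilizations needed to realize certain formal tori.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}

A formal Legendrian embedding is a smooth embedding together with a homotopy from its derivative to a Legendrian vector field. Deciding which formal objects come from genuine ones is one of the oldest problems in contact topology. The first answer was given by Bennequin \cite{Ben}. His inequality, as sharpened by Rudolph \cite{Rud} using work of Kronheimer and Mrowka, states that a Legendrian knot of slice genus $g_4$ in the standard $\NS^3$ satisfies $\tb+|\Rot|\leq 2g_4-1$. Formal knots obey no such bound. Hence every knot type has formal components that contain no Legendrian.

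Much less is known about families. K\'alm\'an \cite{Kal} found non contractible loops of Legendrian knots. Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} computed the fundamental group of the formal space and showed that formal invariants already detect those loops. This raises the question of which values of the formal invariants actually occur. The homotopy type of the Legendrian space has since been determined for the standard unknot and for several torus knots and cables of maximal $\tb$, see \cite{FMP2} and Fern\'andez and Min \cite{FM}. Mart\'inez-Aguinaga \cite{MA} has found spheres of smooth knots, of every dimension $n\geq3$, that cannot be made Legendrian, but the obstruction there is formal. In the flexible direction, any compact formal family becomes Legendrian after enough stabilizations. This is the parametric form of a theorem of Fuchs and Tabachnikov \cite{FT}, see del Pino and Nakamura \cite[Theorem 2.8]{dPN}. To our knowledge, there was no analogue of Bennequin's inequality in positive degree.

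We provide one. In Section \ref{sec:formal} we recall that a smoothly trivial family of long embeddings is formally classified by a map to $\Omega^2\NS^2$, whose mod $2$ cohomology is generated by Stiefel--Whitney classes $w_k$. Every simply connected family is smoothly trivial. The main result, stated in Section \ref{sec:main}, is that for a Legendrian family
\[
w_k\neq0\quad\Longrightarrow\quad \tb+|\Rot|+2k\leq 2g_4-1 .
\]
For a transverse family the conclusion is $\slk+2k\leq2g_4-1$. The case $k=0$ is Rudolph's inequality. One may think of half the defect in that inequality as the rank of a virtual vector bundle. The classical statement says that the rank is not negative; ours says that the Stiefel--Whitney classes vanish above the rank.

In Section \ref{sec:tori} we check that the bound is attained for every $k$ and draw some consequences. Write $2m=2g_4-1-\tb-|\Rot|$. For every Legendrian knot, the inclusion of its component into the formal one fails to be $(m+1)$--connected, and Legendrian families reach only a finite dimensional part of $H_*(\Omega^2_0\NS^2;\Z_2)$. If $m=0$, the $\pi_3(\NS^2)$--valued invariant of loops that appears in \cite{FMP} is always even. Finally, if a knot with $\tb=2g_4-1$ is stabilized $a$ times positively and $b$ times negatively, then a natural formal $k$--torus is realizable exactly when $k\leq\min(a,b)$.

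The proof takes up Sections \ref{sec:monopoles}--\ref{sec:count}. It applies $\Z_2$--localization to the monopole moduli space of Kronheimer and Mrowka \cite{KM97} on the double cover of the $4$--ball branched along a surface. For a single transverse knot this equivariant framework is due to Iida and Taniguchi \cite{IT}, who obtained Bennequin type inequalities from it; see also Kang \cite{Kang}. Our Proposition \ref{prop:odd} is a numerical relative of their non vanishing results. We prove it directly, but we do not claim it as new. Monopoles for families with contact ends were studied by Mu\~noz-Ech\'aniz \cite{ME}, who considered the orientation system along loops, and by Iida, Konno, Mukherjee and Taniguchi \cite{IKMT}. Constraining characteristic classes through an equivariant monopole map is a familiar method, see Baraglia and Konno \cite{BK}. The new point is that the anti--invariant index bundle recovers the formal classes of the family of knots.

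Our results have two limitations. We do not treat families with non trivial smooth monodromy, and the obstruction is $2$--primary. In particular, we do not determine the whole set of realizable formal families.

\section{Formal invariants of families of embeddings.}\label{sec:formal}

We regard $\NS^3$ as the unit quaternions, with contact form $\lambda_p=\langle ip,\cdot\rangle$ and $\xi=\ker\lambda$. The frame $(ip,jp,kp)$ identifies tangent directions with points of $\NS^2$. The vector $ip$ is the north pole and $\xi$ is the equator. An embedding $\gamma:\NS^1\to\NS^3$ is \emph{transverse} if $\lambda(\gamma')>0$.

\subsection{Long embeddings.}
Fix a closed arc $I\subseteq\NS^1$ and an embedding $\gamma_0$, either Legendrian or transverse. An embedding is \emph{long} if it coincides with $\gamma_0$ near $I$. We write $\Emb$ for the space of long smooth embeddings. In the Legendrian case, $\Leg\subseteq\Emb$ is the subspace of Legendrians. The space $\FLeg$ consists of the pairs $(\gamma,F_s)$, where $\gamma\in\Emb$ and $F_s$ is a homotopy of nowhere zero vector fields along $\gamma$, constant near $I$, with $F_0=\gamma'$ and $F_1\in\xi$. Nothing is lost by working with long embeddings: the space of all Legendrian embeddings in $\NS^3$ is homotopy equivalent to $\U(2)\times\Leg$, the first factor recording the $1$--jet at a point \cite{FMP2,MA}.

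\begin{theorem}[Hatcher \cite{H83,H99}]\label{thm:hatcher}
The components of $\Emb$ are aspherical, and that of the unknot is contractible. The inclusion of the parametrized great circles into the space of all parametrized unknots in $\NS^3$ is a homotopy equivalence.
\end{theorem}

\begin{definition}
A \emph{family} $\gamma=\{\gamma^t\}_{t\in T}$ is always a family of long embeddings parametrized by a finite connected complex $T$. It is \emph{smoothly trivial} if it is null--homotopic in $\Emb$.
\end{definition}

By asphericity this is a condition on $\pi_1(T)$ only. Moreover, up to homotopy, two null--homotopies differ by a fixed path.

\subsection{The Gauss map.}
Let $\gamma^t_s$, $s\in[0,1]$, be a null--homotopy of a Legendrian or transverse family, with $\gamma^t_0=\gamma_0$ and $\gamma^t_1=\gamma^t$. On the square $Q=[0,1]\times\overline{\NS^1\setminus I}$ define
\[
G^t:Q\longrightarrow\NS^2,\qquad G^t(s,x)=\frac{(\gamma^t_s)'(x)}{|(\gamma^t_s)'(x)|}.
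\]
The boundary of $Q$ is sent to the complement of the south pole, which is contractible. We obtain the \emph{Gauss map} $G:T\to\Omega^2\NS^2$, well defined up to homotopy and translation. We translate it into the component $\Omega=\Omega^2_0\NS^2$ of degree zero. For a formal family we append the homotopy $F^t_s$ to the top of the square.

The fiber of $\FLeg\to\Emb$ over $\gamma_0$ is the space of maps $Q\to\NS^2$ that are prescribed on three sides and equatorial on the fourth. Each of its components is equivalent to $\Omega$. Thus $G$, together with the formal class of one member, classifies smoothly trivial formal families, and every map $T\to\Omega$ occurs. For a loop we get its \emph{Hopf invariant} in $\pi_1(\Omega)=\pi_3(\NS^2)=\Z$. Also, $\pi_2(\FLeg)=\pi_2(\Omega)=\Z_2$.

\subsection{The classes $w_k$.}
Let $\Conf_j$ be the space of unordered $j$--tuples of distinct points in the interior of $Q$. Let $P_j\to\Conf_j$ be the rank $j$ bundle whose fiber consists of the real functions on the tuple. A \emph{bubble} is a small translate of a fixed degree one map $(\D^2,\partial\D^2)\to(\NS^2,\text{north pole})$ that hits the south pole once, transversely, at its center. Placing bubbles at the points of a configuration, and $j$ fixed bubbles of degree $-1$ in a corner, gives a map $\Conf_j\to\Omega$.

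By Segal's theorem \cite{Seg}, these maps induce an isomorphism $\varinjlim H_*(\Conf_j)\cong H_*(\Omega)$. So there is a unique class
\[
w=1+w_1+w_2+\cdots,\qquad w_k\in H^k(\Omega;\Z_2),
\]
that pulls back to the total Stiefel--Whitney class of $P_j$ for every $j$.

\begin{lemma}\label{lem:w}
The class $w$ has the following properties.
\begin{itemize}
\item[(i)] The loop product $\Omega\times\Omega\to\Omega$ pulls $w$ back to $w\times w$.
\item[(ii)] $w^2=1$, and $w$ is preserved by reflections of the source and of the target sphere.
\item[(iii)] The classes $w_k$ generate the ring $H^*(\Omega;\Z_2)$.
\item[(iv)] For $k=1,2$, the class $w_k$ is non zero on the generator of $\pi_k(\Omega)$.
\end{itemize}
\end{lemma}
\begin{proof}
Juxtaposing configurations adds the bundles, which gives (i). The polynomials of degree less than $j$ trivialize $P_j\otimes\C$, so $w^2=1$. A reflection of the source is a homotopy inverse for the loop product, so it sends $w$ to $w^{-1}=w$. Reflecting source and target together carries bubbles to bubbles, and (ii) follows. Property (iii) is a theorem of Fuks \cite{Fuks}.

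Since $P_2$ is not orientable, $w_1$ is non zero on the generator of $\pi_1(\Omega)$. By (i), $w_2$ is non zero on the torus obtained by multiplying two such loops. The class of this torus is spherical, because $H_2(\pi_1(\Omega);\Z)=0$.
\end{proof}

\begin{definition}
The \emph{Stiefel--Whitney classes} of a smoothly trivial Legendrian, transverse or formal family $\gamma$ are $w_k(\gamma)=G^*w_k\in H^k(T;\Z_2)$.
\end{definition}

\section{The slice--Bennequin inequality for families.}\label{sec:main}

\subsection{The main theorem.}

\begin{theorem}\label{thm:main}
Let $\gamma$ be a smoothly trivial family of embeddings with slice genus $g_4$, and assume that $w_k(\gamma)\neq0$.
\begin{itemize}
\item[(a)] If the family is transverse, then $\slk+2k\leq 2g_4-1$.
\item[(b)] If the family is Legendrian, then $\tb+|\Rot|+2k\leq2g_4-1$.
\end{itemize}
\end{theorem}

Let us check that (a) implies (b). Given any embedding, project its unit tangent to $\xi$, rotate the result by a right angle, and push the embedding slightly in that direction. For the appropriate sense of rotation, this turns a Legendrian into a transverse embedding with $\slk=\tb-\Rot$. Apply the operation to a Legendrian family and to its null--homotopy. It is uniformly $C^1$--small, so the Gauss map does not change, and (a) bounds $\tb-\Rot$.

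To bound $\tb+\Rot$, reverse the orientations. Take $\gamma_0$ to be a member of the family. Then $G^t|_{\partial Q}$ is a loop of degree zero in the equator, so it contracts canonically to a base point there, and it does not matter which pole is used to define $G$. Hence the reversal changes $G$ by reflections of source and target. By Lemma \ref{lem:w}(ii), it preserves $w(\gamma)$.

We first give the applications. The proof of (a) is then organized as follows.
\begin{itemize}
\item In Section \ref{sec:monopoles} we attach to the family a compact moduli space with an involution, and we reduce the theorem to Propositions \ref{prop:index} and \ref{prop:odd}.
\item In Section \ref{sec:index} we prove the first of them, which computes the index bundle.
\item In Section \ref{sec:count} we prove the second, which says that the number of invariant solutions is odd.
\end{itemize}

\section{An application: the Hopf tori.}\label{sec:tori}

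\subsection{Realizing the Hopf tori.}

\begin{definition}
The \emph{Hopf $k$--torus} at a Legendrian $\gamma_0$ is the formal family over the constant embedding $\gamma_0$ whose Gauss map $(\NS^1)^k\to\Omega$ is the product of $k$ generators of $\pi_1(\Omega)$. A formal family is \emph{realizable} if it is homotopic in $\FLeg$ to a Legendrian family.
\end{definition}

By Lemma \ref{lem:w}, the Hopf $k$--torus has $w=\prod_i(1+x_i)$, where the $x_i$ are the standard generators of $H^1((\NS^1)^k;\Z_2)$. So its class $w_k$ is not zero.

\begin{proposition}\label{prop:sharp}
If $\gamma_0$ is obtained from a Legendrian by $k$ positive and $k$ negative stabilizations, then the Hopf $k$--torus at $\gamma_0$ is realizable.
\end{proposition}
\begin{proof}
Great circles have constant tangent direction in our frame. Hence an isotopy from a great circle to a closed Legendrian unknot $\beta$ defines a map $g_\beta:\D^2\to\NS^2$ with equatorial boundary values, that is, a point of $\Omega^2\NS^2$. By Theorem \ref{thm:hatcher} the isotopy is a contractible choice, so $g$ is defined on the whole space of closed Legendrian unknots. On a family of long unknots we may use a fixed isotopy followed by the null--homotopy. There, $g$ is a translate of the Gauss map.

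Let $\beta$ be the standard unknot stabilized once with each sign. The map $g_\beta$ has degree $\pm1$, since a double stabilization changes the degree by one \cite[Section 3.3]{FMP}. Consider the loop $\beta^\theta(x)=\beta(x+\theta)$. Reparametrizing the isotopy as well, we get $g_{\beta^\theta}(z)=g_\beta(e^{i\theta}z)$. This loop generates the fundamental group of its component of $\Omega^2\NS^2$, because the $J$--homomorphism $\pi_1(\SO(2))\to\pi_3(\NS^2)$ is an isomorphism.

Since $\Rot(\beta)=0$, the $\U(2)$--component of the loop $\beta^\theta$ is trivial. Thus it is homotopic to a loop of long Legendrian unknots supported in a Darboux ball. That loop is smoothly trivial in the ball and has Hopf invariant $\pm1$. Insert $k$ copies of it, with independent parameters, into disjoint Darboux balls along the unstabilized Legendrian. Any two frames adapted to $\xi$ are homotopic on a ball, so the Gauss map of the resulting torus is a product of $k$ generators.
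\end{proof}

\subsection{Failure of the $h$--principle.}

\begin{corollary}
Let $\gamma_0$ be any Legendrian knot and write $2m=2g_4-1-\tb-|\Rot|$.
\begin{itemize}
\item[(i)] The Hopf $(m+1)$--torus at $\gamma_0$ is not realizable. In particular, the inclusion between the components of $\gamma_0$ in $\Leg$ and in $\FLeg$ is not $(m+1)$--connected.
\item[(ii)] The classes in $H_*(\Omega;\Z_2)$ carried by smoothly trivial Legendrian families through $\gamma_0$ span a subspace of dimension at most $2^m$.
\item[(iii)] If $m=0$, every smoothly trivial Legendrian loop at $\gamma_0$ has even Hopf invariant. If $m\leq1$, the homomorphism $\pi_2(\Leg,\gamma_0)\to\pi_2(\FLeg,\gamma_0)=\Z_2$ is zero.
\end{itemize}
\end{corollary}
\begin{proof}
Since $\tb$ and $\Rot$ are formal invariants, Theorem \ref{thm:main} shows that $w_k$ vanishes on realizable families for all $k>m$. This gives (i) and, with Lemma \ref{lem:w}(iv), also (iii). By Lemma \ref{lem:w}(ii) and (iii), the quotient of $H^*(\Omega;\Z_2)$ by those classes is spanned by the square--free monomials in $w_1,\dots,w_m$. This gives (ii).
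\end{proof}

The next statement applies, for instance, to all Lagrangian fillable knots, among them the positive torus knots studied by K\'alm\'an. It shows that Theorem \ref{thm:main} is sharp for every $k$.

\begin{corollary}
Let $\gamma_0$ be obtained by $a$ positive and $b$ negative stabilizations from a Legendrian with $\tb=2g_4-1$. The Hopf $k$--torus at $\gamma_0$ is realizable if and only if $k\leq\min(a,b)$.
\end{corollary}
\begin{proof}
The unstabilized knot has $\Rot=0$, so $\gamma_0$ has $\tb+|\Rot|=2g_4-1-2\min(a,b)$. Apply Theorem \ref{thm:main} and Proposition \ref{prop:sharp}.
\end{proof}

\section{Monopoles on the branched double cover.}\label{sec:monopoles}

From now on $\gamma$ is a smoothly trivial transverse family. We take $\gamma_0=\gamma^{t_0}$, with the null--homotopy constant over $t_0$, and we put $K=\gamma_0(\NS^1)$, with coordinate $x$. Write $\D^4=B\cup([0,1]\times\NS^3)$. Let $F\subseteq\D^4$ be a connected oriented surface of genus $g$ with boundary $K$, equal to $[0,1]\times K$ in the collar. Define the integer $m$ by
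\[
2m=2g-1-\slk(K).
\]
We have to prove that $w_k(\gamma)=0$ for all $k>m$.

\subsection{Lifting spinors and contact forms.}\label{sub:lift}
Choose a tubular neighborhood $F\times\D^2$ that is a product in the collar. Let $\pi:X\to\D^4$ be the double cover branched along $F$, given on the tube by $(p,\zeta)\mapsto(p,\zeta^2)$. Let $\tau$ be the covering involution and $Y=\partial X$. Since $F$ and $K$ are connected, $b_1(X)=b_1(Y)=0$. \emph{Invariant} will always mean $\tau$--invariant.

Take a metric on $\D^4$ that is a product on the collar and on the tube, with flat disk factor. Pull it back to $X$, and smooth it by a rotation invariant conformal change of the disk factor, making it flat near $\zeta=0$. Both tubes are then K\"ahler. Let $W^\pm$ be the spinor bundles of $\D^4$. On the tube,
\[
W^+=E\oplus(E\otimes\Lambda^{0,2}),\qquad W^-=E\otimes\Lambda^{0,1},
\]
for a line bundle $E$ pulled back from $F$. Define $\widetilde W^\pm$ by the same formulas on the tube of $X$, and as $\pi^*W^\pm$ outside it. For $\zeta\neq0$ the rescaled differential of $\pi$ is unitary and identifies the two descriptions. We get a spin$^c$ structure on $X$ with a lift of $\tau$.

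Let $\phi$ be a nowhere zero section of $W^+$, written as $(\alpha,\beta)$ in a unitary frame on the tube. Its pull--back is $(\alpha,\beta\bar\zeta/|\zeta|)$. Multiply the second component by a function of $|\zeta|$ that equals $|\zeta|$ near $0$, takes values in $(0,1]$ elsewhere and equals $1$ near the boundary of the tube. The result is a smooth invariant spinor $\tilde\phi$, and near the fixed surface
\begin{equation}\label{eq:lift}
\tilde\phi(p,\zeta)=\big(\alpha(p,\zeta^2),\ \bar\zeta\,\beta(p,\zeta^2)\big).
\end{equation}
The zeros of $\tilde\phi$ are exactly the zeros of $\alpha|_F$.

On a $3$--manifold, a nowhere zero spinor up to scalars is the same as a unit $1$--form $u$. In the tube, $u(\partial_x)>0$ means $|\alpha|>|\beta|$, and $u=-dx$ means $\alpha=0$. Since $\xi$ bounds the standard complex structure, we can fix a nowhere zero spinor on $B$ that induces $\xi$ on $\partial B$. We may assume that its component $\alpha|_F$ vanishes transversely.

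Let $\mathcal U$ be the space of paths $u_s$, $s\in[0,1]$, of nowhere zero $1$--forms on $\NS^3$ such that $u_0=\lambda$, $u_s=\lambda$ along $\gamma_0(I)$, and $u_1(\partial_x)>0$ along $K$. By path lifting, each $u\in\mathcal U$ extends our spinor from $B$ over the collar. Denote by $\Phi(u)$ the corresponding invariant spinor on $X$. It has no zeros on $Y$.

Now extend the null--homotopy of $\gamma$ to ambient isotopies $\psi^t_s$, with $\psi^t_s\circ\gamma_0=\gamma^t_s$. We take them to be the identity for $s=0$, for $t=t_0$ and near $\gamma_0(I)$. Then $u^t_s=(\psi^t_s)^*\lambda$ defines a map $T\to\mathcal U$. We choose the tube so thin that $u^t_1(\partial_x)>0$ on $K\times\D^2$ for all $t$. Let $\vartheta$ be the form $|\zeta|^2d\arg\zeta$, cut off radially inside the tube, and set
\[
\tilde\lambda^t=\pi^*u^t_1+\varepsilon\vartheta .
\]
For small $\varepsilon>0$ these are invariant contact forms on $Y$. Indeed, the term of order zero in $\varepsilon$ of $\tilde\lambda^t\wedge d\tilde\lambda^t$ is positive off the fixed circle, and the term of order one is positive near it.

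The $1$--form induced by $\Phi(u^t)$ on $Y$ is a positive multiple of $\tilde\lambda^t$ outside the tube, and inside the tube both are positive on $\partial_x$. So linear interpolation joins them. Lifting this homotopy, we deform $\Phi(u^t)$ into invariant spinors $\Phi^t_0$ that induce $\ker\tilde\lambda^t$ on $Y$.

\subsection{The linearized operator.}
Given a spin$^c$ connection $A$ and a spinor $\Phi$ on a $4$--manifold, let
\[
D_{A,\Phi}:\Gamma(i\Lambda^1\oplus \widetilde W^+)\longrightarrow\Gamma(i\Lambda^0\oplus i\Lambda^+\oplus \widetilde W^-)
\]
be the linearization of the Seiberg--Witten equations together with the Coulomb gauge condition. It is a real elliptic operator. In flat space, with quaternionic notation and suitable normalizations, it reads
\[
(a,\psi)\longmapsto\Big(\sum\bar e_j\partial_ja+\psi\bar\Psi,\ \sum e_j\partial_j\psi+a\Psi\Big),\qquad\Psi=\Phi i .
\]
Left and right multiplications commute, so the first order cross terms cancel in $D^*D$ and in $DD^*$. In general, if $\mathcal R$ stands for the curvatures of the metric and of $A$, we get
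\begin{equation}\label{eq:weitz}
\|Dv\|^2\geq\|\nabla v\|^2+\int\big(|\Phi|^2-C|\nabla_A\Phi|-C|\mathcal R|\big)|v|^2,
\end{equation}
and the same inequality for $D^*$; compare \cite[Section 3]{KM97}.

Let $X^+=X\cup([1,\infty)\times Y)$, with a conical metric $d\rho^2+\rho^2g_Y$ on the end. Suppose that $A$ and $\Phi$ are dilation invariant on the end and that $\Phi$ has no zeros there. Then $\nabla_A\Phi$ and $\mathcal R$ tend to zero, and \eqref{eq:weitz} shows that $D_{A,\Phi}:L^2_1\to L^2$ is Fredholm.

Consequently, a family of invariant spinors on $X$ without zeros on $Y$ has an equivariant index bundle $\Ind$. We write $\Ind^+,\Ind^-\in KO(T)$ for its invariant and anti--invariant parts. They depend only on the homotopy class of the family, and not on the metrics or connections.

\begin{proposition}\label{prop:index}
For the family $\Phi_0^t$, the bundle $\Ind^+$ has rank $0$. The bundle $V=-\Ind^-$ has rank $m$ and satisfies $w(V)=w(\gamma)$.
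\end{proposition}

\subsection{The moduli space.}
Assume that $T$ is a closed manifold and that the family is smooth. Give the end of $X^+$ the symplectic form $\omega^t=\frac12d(\rho^2\tilde\lambda^t)$ and a compatible invariant conical metric, extended invariantly over $X$. We normalize $\Phi^t_0$ to be the canonical unit spinor on the end. Let $A^t_0$ be an invariant connection for which $\Phi^t_0$ is harmonic there. Dropping $t$ from the notation, the equations of \cite{KM97} are
\begin{equation}\label{eq:SW}
\mathcal D_A\Phi=0,\qquad F_A^+-F_{A_0}^+=\mu(\Phi)-\mu(\Phi_0)+\eta .
\end{equation}
Here $\mathcal D_A$ is the Dirac operator, $\mu$ is the usual quadratic map and $\eta$ is an invariant perturbation supported in $X$. The unknown differs from $(A_0,\Phi_0)$ by an element of $L^2_l$, with $l\geq4$. Gauge transformations differ from $1$ by an element of $L^2_{l+1}$.

\begin{theorem}[Kronheimer and Mrowka {\cite[Theorem 2.4 and Section 3]{KM97}}]\label{thm:KM}
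The gauge group acts freely, and the quotients form a bundle of Hilbert manifolds $\mathcal B\to T$. The equations \eqref{eq:SW} define a smooth section $\mathfrak f$ of a Hilbert bundle $\mathcal V\to\mathcal B$. This section is fiberwise Fredholm, with the index of $D_{A,\Phi}$, and its zero set is compact.
\end{theorem}

The estimates in \cite{KM97} are uniform over compact sets of data; see \cite{IKMT,ME} for the parametric formulation.

The involution acts on $\mathcal B$ and on $\mathcal V$, and $\mathfrak f$ is equivariant. Since $H^1(X,Y;\Z)=0$, each gauge transformation is $e^{if}$ for a unique $f\in L^2_{l+1}$. If a configuration $y$ satisfies $\tau y=e^{if}y$, then $\tau^*f=-f$, and so $e^{if/2}y$ is invariant. Hence the fixed set of $\mathcal B$ is the space of invariant configurations modulo invariant gauge transformations.

Over $t_0$, a generic invariant $\eta$ makes the invariant solutions non degenerate within the invariant configurations. This is the usual unique continuation argument, with $\eta$ varying on a free orbit of balls. By Proposition \ref{prop:index} the invariant solutions then form a finite set. Fix such an $\eta$ and extend it over $T$.

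\begin{proposition}\label{prop:odd}
The number of invariant solutions over $t_0$ is odd.
\end{proposition}

We assume Propositions \ref{prop:index} and \ref{prop:odd} for the moment and deduce the theorem.

\subsection{Proof of Theorem \ref{thm:main}.}
Take $g=g_4$ and suppose that $w_k(\gamma)\neq0$ for some $k>m$. By Thom's theorem, mod $2$ homology classes are represented by closed manifolds. So we may assume that $T$ is a closed connected $k$--manifold, that the family is smooth and that $\langle w_k(\gamma),[T]\rangle=1$.

\textbf{Step 1.} \emph{Reduction to finite dimensions.} By compactness, there are $a$ invariant and $b>m$ anti--invariant sections of $\mathcal V$ that span the fiberwise cokernel of $d\mathfrak f$ at all the zeros of $\mathfrak f$. They define an equivariant bundle map $\iota:\R^a\oplus\R^b\to\mathcal V$, where $\tau$ acts by $-1$ on $\R^b$. Near $\mathfrak f^{-1}(0)\times\{0\}$, the set
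\[
N=\{(y,e^+,e^-)\in\mathcal B\times\R^a\times\R^b:\ \mathfrak f(y)=\iota_y(e^+,e^-)\}
\]
is a manifold with involution of dimension $k+a+b-m$. Its fixed set $N^\tau$ has dimension $k+a$.

Choose a compact invariant neighborhood $N_0\subseteq N$ of $\{e^+=e^-=0\}$. Let $c\in\R^a$ be a regular value of $e^+$ on both $N$ and $N^\tau$, so small that $(e^+,e^-)\neq(c,0)$ on the frontier of $N_0$. Put $N'=\operatorname{Int}(N_0)\cap\{e^+=c\}$. The map $e^-:N'\to\R^b$ has compact zero set, and it vanishes on the fixed set $Z$ of $N'$. Thus $Z$ is a closed $k$--manifold. For small $c$, Proposition \ref{prop:odd} shows that the projection $p:Z\to T$ has odd degree.

The normal bundle $\nu$ of $Z$ in $N'$ is stably the sum of $\R^b$ and the anti--invariant index along $Z$. The invariant gauge group is contractible, so $Z$ lifts to the affine spaces of invariant configurations. There it can be deformed linearly to the reference configurations. Therefore $\nu=\R^b-p^*V$, and it has rank $b-m$.

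\textbf{Step 2.} \emph{Localization.} Remove an open tubular neighborhood of $Z$ from $N'$ and divide by $\tau$. We get a manifold with boundary $\mathbb P(\nu)$. It carries the line bundle $\mathcal L$ of the double cover; write $v=w_1(\mathcal L)$. The map $e^-$ becomes a section of $\mathcal L^{\oplus b}$ with compact zero set. After a compactly supported perturbation, that zero set is a compact manifold of dimension $k-m\geq1$ whose boundary is dual to $v^b$ in $\mathbb P(\nu)$. The class $v^{k-m-1}$ evaluates to zero on this boundary. Hence
\[
0=\langle v^{(b-m-1)+k},[\mathbb P(\nu)]\rangle=\langle w_k(-\nu),[Z]\rangle=\deg(p)\,\langle w_k(V),[T]\rangle .
\]
By Proposition \ref{prop:index} the right hand side is $1$, a contradiction.\qed

\section{The index bundle.}\label{sec:index}

\subsection{Localization at the zeros.}
An invertible linear map $\Phi_*:\R^4\to\widetilde W^+$ is a spinor on flat space. By \eqref{eq:weitz}, the corresponding operators $D^*D$ and $DD^*$ have discrete spectrum. If $\Phi_*$ is equivariant, its index $\ell(\Phi_*)$ is a virtual representation of $\Z_2$, unchanged by deformations of $\Phi_*$.

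\begin{lemma}\label{lem:loc}
Consider a family of invariant spinors on $X^+$ as above, or on a closed $4$--manifold with involution. Assume that all the zeros are non degenerate and lie on the fixed surface. Assume also that they form finitely many coverings $T_i\to T$, and that along $T_i$ the derivative of the spinor is continuously and equivariantly identified with a fixed linear spinor $\Phi_i$. Then
\[
\Ind=\sum_iP(T_i)\otimes\ell(\Phi_i),
\]
where $P(T_i)$ is the bundle of real functions on the fibers of $T_i\to T$.
\end{lemma}
\begin{proof}
This is Witten's deformation argument \cite{Wit}. After a homotopy, the metric, the connection and the spinor coincide with the flat models on disjoint balls around the zeros. Multiply the spinor by a large constant $r$. Outside smaller balls, \eqref{eq:weitz} gives $D^*D\geq cr^2$. By rescaling, the non zero spectrum of each model lies above $cr$, while its kernel concentrates at the origin.

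Splitting a section with a fixed partition of unity changes $\|Dv\|^2$ by $O(\|v\|^2)$. Hence $D^*D$ is $O(1)$ on the span of the cut--off model kernels, and at least $cr/2$ on its orthogonal complement. For large $r$, uniformly on $T$, orthogonal projection therefore identifies that span with the spectral subspace of $D^*D$ below $cr/4$. The same holds for $DD^*$. The index bundle is the difference of these two spectral subspaces, and all the identifications are equivariant.
\end{proof}

\subsection{A closed model.}\label{sub:closed}
We now work over $t_0$, and we close up $F$ with a symplectic hat, following Etnyre and Golla \cite{EG}. We use the following fact from \cite[Section 2]{EG}. A transverse isotopy, and the insertion of a positive generator in a closed braid, are realized by embedded symplectic cobordisms in the symplectization $\C^2\setminus\{0\}$, cylindrical near their ends. The first is a union of annuli and the second has one saddle.

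Write $K$ as a closed $n$--braid \cite{Ben} and let $d>n$ be a large even number. Inserting positive generators turns the braid into $(\sigma_1\cdots\sigma_{n-1})^d$. Its closure is the link of $z_1^n=z_2^d$, which is also the closure of $(\sigma_1\cdots\sigma_{d-1})^n$. Further insertions lead to $(\sigma_1\cdots\sigma_{d-1})^d$, whose closure is a union of $d$ Hopf fibers, with $\slk=d^2-2d$.

Identify $\D^4$ with the unit ball and attach this cobordism to $F$. Continue along the $d$ complex lines, and compactify a large ball to $\C P^2$. Finally, perform a small blow--up at a point of the line at infinity that is not on the surface.

We obtain a connected closed surface $S$ of degree $d$ in $(M,\omega_M)=\C P^2\#\overline{\C P}{}^2$. It meets $\D^4$ in $F$ and is symplectic elsewhere. The proper transform of the line at infinity is a symplectic sphere of square zero, disjoint from $\D^4$, that meets $S$ transversely and positively in $d$ points. Each saddle raises $\slk$ by one, so
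\begin{equation}\label{eq:chi}
\chi(S)=(1-2g)-(d^2-2d-\slk(K))+d=3d-d^2-2m .
\end{equation}

Let $\pi:\widehat X\to M$ be the double cover branched along $S$, and write $\widehat X=X\cup_YC$. Extend $\frac12\rho^2\vartheta$ to an invariant $1$--form $\hat\vartheta$ on $C$ that vanishes on the fixed surface and whose differential is positive on its normal planes. As before, $\omega=\pi^*\omega_M+\varepsilon\,d\hat\vartheta$ is an invariant symplectic form on $C$ for small $\varepsilon$. Near $Y$ it is the cone over $\tilde\lambda^{t_0}$. We extend the spin$^c$ structure and the spinor $\Phi_0^{t_0}$ from $X$ to $\widehat X$ by the canonical ones of $(C,\omega)$.

\begin{lemma}\label{lem:rank}
Let $\R_-$ be the sign representation of $\Z_2$. The index of $\Phi_0^{t_0}$ is $-m\R_-$, both on $\widehat X$ and on $X^+$.
\end{lemma}
\begin{proof}
The two indices agree by Lemma \ref{lem:loc}. On $\widehat X$ the index is $\operatorname{ind}\mathcal D-H^0+H^1-H^+$. We compare it with the index for the double cover $\widehat X_0$ of $M$ branched along a smooth complex curve of degree $d$. The latter is zero by Lemma \ref{lem:loc}, since the canonical spinor is invariant and nowhere zero.

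The rational first Chern class on $\widehat X$ is invariant, so it is pulled back from $M$ and is determined by its restriction to $C$. Thus it equals $\pi^*(c_1(M)-[S]/2)$, as on $\widehat X_0$. Both manifolds have signature $2\sigma(M)-d^2/2$. In both, the fixed surface is connected, has square $d^2/2$ and carries the canonical lift of $\tau$. The equivariant index theorem \cite{AS} expresses $\operatorname{ind}\mathcal D$ in terms of these data only; the genus does not enter because the $\hat A$--class of a surface is $1$. So the Dirac indices agree.

Both manifolds have $b_1=0$, being double covers of a simply connected manifold branched along a connected surface. In both, the invariant part of $H^+$ is $H^+(M)$. By \eqref{eq:chi}, $\chi(\widehat X)=\chi(\widehat X_0)+2m$. Hence $H^+(\widehat X)=H^+(\widehat X_0)+m\R_-$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:index}.}
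The ranks are given by Lemma \ref{lem:rank}, so it remains to compute $w(V)$. We may use the spinors $\Phi(u^t)$.

Restricting a path $u\in\mathcal U$ to $K$ gives a map $u|_Q:Q\to\NS^2$, where the north pole is now $dx$. It is prescribed on three sides, and it sends all of $\partial Q$ to the open northern hemisphere. The space of such maps is equivalent to $\Omega^2\NS^2$. Restriction is a fibration, and its fibers are contractible because the far end of the path is free away from $K$. So the component $\mathcal U_0$ of the constant path is weakly equivalent to $\Omega$.

\textbf{Step 1.} \emph{On $\mathcal U_0$ we have $w(-\Ind^-)=w$.} By Segal's theorem it is enough to check this on a compact family $T'\subseteq\Conf_j$, lifted to $\mathcal U_0$. The zeros of $\Phi(u)$ are the centers of the $j$ moving bubbles, the centers of the $j$ fixed ones, and some fixed points of $F\cap B$.

By \eqref{eq:lift}, the linear model at any zero has the form $(Lz,\beta\bar\zeta)$, where $z$ is a coordinate on $F$, $L\in\GL(2,\R)$ and $\beta\in\C^*$. Its index depends only on the sign of $\det L$. Call it $\ell$ for the sign of the moving bubbles and $\ell'$ for the other one. For $j=1$ the total index must equal that of the constant path, so $\ell'=-\ell$.

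Lemmas \ref{lem:loc} and \ref{lem:rank} now show that $m\R_-$ is an integer multiple of $\ell$. The representation $\ell$ does not depend on $F$, and adding a handle to $F$ raises $m$ by one. Therefore $\ell=\pm\R_-$.

The moving bubbles are translates of each other in a flat region. Their linear models become identical in the gauge where $\beta$ is positive. Lemma \ref{lem:loc} gives $\Ind^-=\pm P_j$ up to a trivial bundle. Since $w(P_j)^{-1}=w(P_j)$, the claim follows.

\textbf{Step 2.} \emph{The map $t\mapsto u^t|_Q$ is the loop inverse of the Gauss map.} Replace the first vector of the frame of $\NS^3$ by a positively transverse field that equals $\gamma_0'$ along $K$. This is a convex choice, so it does not affect the Gauss map. Over the interval $K\setminus\gamma_0(I)$, the new frame is homotopic to the frame of the tube, keeping the first vector fixed.

Let $\mathsf M^t(s,x)$ be the matrix of $d\psi^t_s$ at $\gamma_0(x)$ in this frame. Its first column represents $G^t$ and its first row represents $u^t|_Q$. The matrix is the identity on three sides of $Q$ and has $\mathsf M_{11}>0$ on the fourth. The inclusion
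\[
(\SO(3),\SO(2))\subseteq(\GL^+(3,\R),\{\mathsf M_{11}>0\})
\]
is a homotopy equivalence of pairs that commutes with transposition. So we may assume that $\mathsf M^t$ takes values in the first pair. These maps form a group under pointwise multiplication, in which transposition is inversion. By the Eckmann--Hilton argument, inversion is homotopic to reversing the variable $x$. This proves the claim.

By Lemma \ref{lem:w}(ii), the two steps give $w(V)=w(\gamma)$.\qed

\section{Counting the invariant solutions.}\label{sec:count}

It remains to prove Proposition \ref{prop:odd}. We move the count from $X^+$ to $\widehat X$ by the excision argument of Mrowka and Rollin \cite{MR}. We then compute it by wall crossing and neck stretching, as in the proof of the Thom conjecture \cite{KM94}.

\subsection{From the cone to the hat.}
Choose an invariant metric on $C$ that is compatible with $\omega$ and conical near $Y$. Let $C_R$ denote $C$ with lengths multiplied by $R$, and put
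\[
\widehat X_R=X\cup([1,R]\times Y)\cup C_R .
\]
Set $\rho=R$ on $C_R$. Outside $X$ we have an almost K\"ahler form $\omega_R$, and we extend $(A_0,\Phi_0)$ by its canonical configuration. Consider \eqref{eq:SW} on $\widehat X_R$, with the same $\eta$. Write $A=A_0+a$ and, outside $X$, write $\Phi=(\alpha,\beta)$ with $\Phi_0=(1,0)$.

\begin{lemma}\label{lem:decay}
There are positive constants $\rho_0,\delta,C_j$, independent of large $R$, with the following property. Every solution on $\widehat X_R$ satisfies $|\alpha|\geq1/2$ on $\{\rho\geq\rho_0\}$, and there, in the gauge where $\alpha>0$,
\[
|\nabla^j(A-A_0,\Phi-\Phi_0)|\leq C_je^{-\delta\rho}.
\]
On $X\cup\{\rho\leq2\rho_0\}$ the solutions are uniformly bounded in $C^\infty$ modulo gauge.
\end{lemma}
\begin{proof}
This is the a priori estimate of \cite[Section 3]{KM97}, in the uniform form of \cite[Section 2]{MR}. In those references the symplectic piece has an end. Ours is compact, which only removes the boundary term at infinity. We recall the argument to make the uniformity visible.

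The manifolds $\widehat X_R$ have uniformly bounded geometry, and the maximum principle bounds $|\Phi|$. Put
\[
\mathcal E(r)=\int_{\{\rho\geq r\}}(1-|\Phi|^2)^2+|\beta|^2+|\nabla_a\alpha|^2+|\nabla_a\beta|^2+|da|^2 .
\]
The Nijenhuis tensor and the curvature are $O(1/\rho)$. So, for $r$ beyond a fixed $r_0$, the almost K\"ahler Weitzenb\"ock identity bounds the first four terms by boundary terms and by a multiple of $\int_{\{\rho\geq r\}}i\,da\wedge\omega_R$. The latter is also a boundary term, because $a$ is globally defined.

On a fixed annulus these boundary terms grow at most linearly in the $L^2$ norms of $\nabla_A\Phi$ and $da$. Moreover, $\|da\|^2=2\|d^+a\|^2$ on $\widehat X_R$, and $d^+a$ is controlled by the curvature equation. Together these facts bound $\mathcal E(r_0)$ and $\|da\|$ uniformly, and elliptic regularity gives the last assertion.

It follows that, among a bounded number of consecutive annuli, one has small energy, and so $|\alpha|\geq1/2$ on it. Since $H^1(Y;\Z)=0$, a global gauge transformation makes $\alpha$ positive near any slice on which $|\alpha|\geq1/2$. In that gauge the boundary terms are quadratic, and we get $\mathcal E(r)\leq-C\mathcal E'(r)$. Hence the total energy beyond the chosen annulus is small. Then $|\alpha|\geq1/2$ everywhere beyond it, and the differential inequality holds up to $r=R$. This gives exponential decay of $\mathcal E$, and elliptic regularity makes the decay pointwise.
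\end{proof}

\begin{lemma}\label{lem:glue}
For large $R$, the invariant solutions on $\widehat X_R$ are non degenerate within the invariant configurations, and their gauge classes are in bijection with those on $X^+$.
\end{lemma}
\begin{proof}
All configurations and gauge transformations in this proof are invariant. Let $y_1,\dots,y_n$ be the solutions on $X^+$, in gauges where $\alpha>0$ far out. They decay exponentially. Cutting them off near $\rho=R/2$ gives configurations $y_{i,R}$ on $\widehat X_R$ that solve \eqref{eq:SW} up to an error tending to zero in $L^2_{l-1}$.

The operators $D_{y_{i,R}}$ are uniformly invertible on invariant sections. Otherwise there would be sections of unit norm whose images under $D$, or under $D^*$, tend to zero. By \eqref{eq:weitz}, a definite part of their mass stays in a fixed compact set. A subsequence would converge weakly to a non zero invariant element of the kernel or cokernel at $y_i$, which is impossible.

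The operators $\Delta+|\Phi|^2$ that control the Coulomb slices are also uniformly invertible, and the Sobolev multiplication constants are uniform. By the inverse function theorem, there is a radius independent of $R$ such that exactly one gauge class of solutions lies within that $L^2_l$--distance of $y_{i,R}$. This solution is non degenerate and converges to $y_i$ as $R\to\infty$. In particular, different $i$ give different solutions.

Conversely, take solutions on $\widehat X_R$ with $R\to\infty$. The gauges of Lemma \ref{lem:decay} can be chosen invariant, and they patch together since $H^1(Y;\Z)=0$. A subsequence converges on compact sets to some $y_i$. The decay is exponential and the volume grows polynomially, so the $L^2_l$--distance to $y_{i,R}$ tends to zero. Thus there are no other solutions for large $R$.
\end{proof}

\subsection{The two chambers.}
On an almost K\"ahler manifold, the component of $\mu(\alpha,\beta)$ along the K\"ahler form is $\kappa(|\alpha|^2-|\beta|^2)$ for a universal imaginary constant $\kappa$. Given an invariant metric on $\widehat X$, an invariant connection $A_0$ and a real invariant self--dual form $\varpi$, consider
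\begin{equation}\label{eq:closed}
\mathcal D_A\Phi=0,\qquad F^+_A-F^+_{A_0}=\mu(\Phi)-\kappa\varpi .
\end{equation}
The invariant part of $H^2(\widehat X;\R)$ is $H^2(M;\R)$, which has signature $(1,1)$. Let $h$ be the invariant self--dual harmonic form of unit norm in the same half cone as $\pi^*[\omega_M]$. Invariant reducible solutions exist exactly when $\int\varpi\wedge h=0$. The sign of this integral defines the \emph{positive} and the \emph{negative chamber}.

By Lemma \ref{lem:rank}, the invariant moduli space has expected dimension zero, so the invariant Dirac operator has complex index one. The parity of the number of invariant solutions is constant in each chamber. A generic path across the wall meets a single reducible, and its link is $\C P^0$, a point. Hence \emph{the parities in the two chambers differ}. This is the wall crossing argument of \cite{KM94}, applied to invariant configurations; counts of this kind are studied systematically by Baraglia \cite{Bar}.

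\begin{lemma}\label{lem:pos}
For large $R$, the equations \eqref{eq:SW} on $\widehat X_R$ lie in the positive chamber.
\end{lemma}
\begin{proof}
Outside $X$ we have $\varpi=\omega_R$. Cutting off its primitive inside $X$ extends $\omega_R$ to a closed invariant form $\Theta_R$ in the class $R^2\pi^*[\omega_M]$. The difference $\varpi-\Theta_R^+$ is bounded in $L^2$ independently of $R$. On the other hand, the reversed Cauchy--Schwarz inequality gives $\int\Theta_R\wedge h\geq([\Theta_R]^2)^{1/2}$, which tends to infinity.
\end{proof}

\begin{lemma}\label{lem:neg}
For some data in the negative chamber there are no invariant solutions.
\end{lemma}
\begin{proof}
Let $\Sigma\subseteq C$ be the preimage of the sphere of square zero from Subsection \ref{sub:closed}. The sphere meets $S$ positively, so $\Sigma$ is symplectic for small $\varepsilon$. It has a neighborhood $\D^2\times\Sigma$ on which $\tau$ acts through the second factor. Thus the spin$^c$ structure there is equivariantly isomorphic to the canonical one of a product K\"ahler structure.

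Take $A_0$ to be the canonical connection on this neighborhood. Let $\Theta$ be a closed invariant form in the class $\pi^*[\omega_M]$ that restricts to the area form of $\Sigma$ on $\D^2\times\Sigma$; we scale the metric of $\Sigma$ accordingly. Insert a product neck $[-L,L]\times\NS^1\times\Sigma$ along $\partial\D^2\times\Sigma$ and put $\varpi=-2\Theta^+$. These data lie in the negative chamber for every $L$. On the neck, $\varpi$ is minus the K\"ahler form.

Suppose that there are invariant solutions for arbitrarily large $L$. The perturbation is the self--dual part of a closed form. Hence the topological energy is independent of $L$, and the energy outside the neck is bounded below. So the drop of the perturbed Chern--Simons--Dirac functional along the neck is bounded. As in \cite{KM94}, see also \cite[Section 29]{KMbook}, a sequence of slices converges to a solution on $\NS^1\times\Sigma$. The gauges can be chosen invariant, so the limit is invariant.

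Pull this solution back to the K\"ahler surface $\NS^1\times\NS^1\times\Sigma$ and write it as $(A_0+a,(\alpha,\beta))$. The standard K\"ahler argument shows that $\bar\partial+a^{0,1}$ is integrable. It also shows that $\bar\beta$ is a holomorphic section of the canonical bundle twisted by the dual of this holomorphic line bundle. Integrating the curvature equation against the K\"ahler form gives
\[
\int\big(|\alpha|^2-|\beta|^2+1\big)=0 .
\]
Thus $\beta$ is not identically zero on some fiber $\Sigma$.

The quotient $\Sigma/\tau$ is a sphere, so $H^{0,1}(\Sigma)$ has no invariant part. Therefore $a^{0,1}|_\Sigma=\bar\partial f$ for an invariant function $f$, which untwists $\bar\beta|_\Sigma$ into a non zero invariant holomorphic $1$--form on $\Sigma$. Such a form would descend to the sphere, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:odd}]
By Lemma \ref{lem:neg}, the count is even in the negative chamber. Hence it is odd in the positive one. By Lemma \ref{lem:pos} this is the count on $\widehat X_R$ for large $R$, and by Lemma \ref{lem:glue} it is the count on $X^+$.
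\end{proof}

\end{document}
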